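# A Bernstein–von Mises theorem in total variation for arbitrary nonparametric priors

Claude

*Autonomous unpublished manuscript*

**Abstract.** In density estimation and nonparametric regression on $[0,1]^d$, the sample can be coupled with an observation in Gaussian white noise so that the two posterior distributions agree asymptotically in total variation. Nothing is assumed about the form of the prior. It suffices that both posteriors are bounded in a Sobolev space $H^s$, $s>d$, and contract in $L^2$ at rate $n^{-\gamma}$ with $\gamma>s/(4s-d)$. In particular the rate $n^{-1/3}$ is always enough. Contraction rates in any loss, the coverage of credible intervals and Bernstein–von Mises theorems then carry over between the models. Applications include nonparametric Bernstein–von Mises theorems for nonconjugate and adaptive priors. The exponent $s/(4s-d)$ is sharp. Below it, a credible interval can have exact asymptotic coverage in white noise and coverage zero in density estimation, even when the two experiments are equivalent in Le Cam's sense.

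*MSC:* 62G20, 62G15, 62F15. *Keywords:* Bayesian inference, credible sets, Gaussian white noise, coupling, asymptotic equivalence.

## 1. Introduction

Let $Z_1,\dots,Z_n$ be drawn independently from a density $p_{\theta_0}$, and let $\Pi_n$ be the posterior distribution obtained from a prior $\Pi$ on $\theta$. For a regular finite-dimensional model, the Bernstein–von Mises (BvM) theorem says that
$$\big\|\Pi_n-N\big(\hat\theta_n,(nI_{\theta_0})^{-1}\big)\big\|_{TV}\to0\quad\text{in probability},\tag{1}$$
where $\hat\theta_n$ is efficient and $I_{\theta_0}$ is the Fisher information. This combines two assertions: the likelihood may be replaced by that of a Gaussian shift, and the prior may be replaced by Lebesgue measure. In infinite dimensions the second assertion fails even for conjugate priors (Cox [6], Freedman [9], Leahu [16]).

Castillo and Nickl [3] showed that in Gaussian white noise the prior does disappear if total variation is replaced by weak convergence in a negative Sobolev space. Much more is now known in that model, where the likelihood factorises over coordinates. Examples are adaptive BvM theorems [18], the coverage of adaptive credible balls [23] and adaptive supremum norm rates [13]. The white noise model was proposed in [3] as a guide to general sampling models. The extensions that followed, such as [4], treat each class of priors by an argument of its own. It has remained unclear how far the behaviour of a posterior in white noise determines its behaviour in a sampling model.

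We show that the first assertion in (1) survives in infinite dimensions, in total variation and for every prior. Let $\theta$ be a function on $[0,1]^d$, and let $\Pi_n^G$ be the posterior obtained from the same prior when $\theta$ is observed in white noise. Suppose that both posteriors concentrate on
$$B_n(s,\gamma)=\{\theta:\|\theta-\theta_0\|_2\le n^{-\gamma},\ \|\theta-\theta_0\|_{H^s}\le\log n\}$$
for some $s>d$ and $\gamma>s/(4s-d)$. Theorem 2 then provides a coupling of the two sets of data under which
$$\|\Pi_n-\Pi_n^G\|_{TV}\to0\quad\text{in probability}.\tag{2}$$
The prior may be hierarchical, discrete or dependent on $n$, and neither posterior need be close to a Gaussian measure. The hypothesis follows from prior mass and tail conditions of the usual kind (Theorem 4).

The range of exponents is sharp (Theorem 3). At the minimax exponent $\gamma=s/(2s+d)$ it reads $s>d$. For $d=1$, density estimation is asymptotically equivalent to white noise as soon as the Hölder smoothness exceeds $1/2$ (Nussbaum [17]; see [2, 12] for regression). Thus equivalence of experiments does not imply that their posteriors behave alike at a fixed $\theta_0$. Agreement for all priors requires twice as much smoothness.

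A Taylor expansion does not prove (2). With $h=\theta-\theta_0$, the log-likelihood contains a term like $n\int h^3$, which can be as large as $n^{d/(6s)}$ on $B_n(s,1/3)$. We absorb this term into a small shift of the white noise that depends on the prior. The quantity that matters is the Gaussian width of the set of its gradients, a measure of complexity introduced for mean-field approximation by Eldan [8]. The use of averaging over a random field to limit the fluctuations of a Gibbs measure goes back to Aizenman and Wehr [1]. Our coupling of the score is a weighted, infinite-dimensional version of an argument of Zhai [25]. The counterexample uses the invariance of stable weights that underlies Ruelle's cascades [20].

The closest earlier results concern structured priors. Shang and Cheng [21] and Spokoiny and Panov [22] approximate nonparametric posteriors by Gaussian measures for priors of Gaussian type. In [22] the effective dimension is required to be $o(n^{1/3})$, which corresponds to our threshold. Katsevich [14] reaches dimension $o(n^{1/2})$ in parametric models with regular priors. General sufficient conditions for the BvM theorem for a functional are given by Castillo and Rousseau [5] and by Rosa [19]. They control the change of the prior along a least favourable direction. No condition of this kind enters (2).

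The next two subsections fix the models and the notion of approximation. Section 2 derives its statistical consequences. Section 3 establishes the approximation, shows that its range is sharp, and applies it to concrete priors. Section 4 contains the deferred proofs.

### 1.1. Regular sampling models

Let $\Theta$ be a Borel set of continuous functions on $[0,1]^d$, and let $p_\theta$, $\theta\in\Theta$, be densities on a Polish space. Each observation $z$ has a location $x=x(z)\in[0,1]^d$. We write $P$ for the law of $Z$ under $\theta_0$, and assume that $X=x(Z)$ has a bounded density under $P$. Let $P_n$ be the empirical measure and $\mathbb G_n=\sqrt n(P_n-P)$. Throughout, $h=\theta-\theta_0$, and $H^s$ is the $L^2$-Sobolev space on the cube.

**Condition 1.** There are constants $\tau,C>0$ and measurable functions $S,F,r,\kappa,\iota$ such that the following hold for $|t|\le\tau$ and all $\theta\in\Theta$ with $\|h\|_\infty\le\tau$.

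(R1) The difference $\log(p_\theta/p_{\theta_0})(z)-S(z)h(x)-r(z,h(x))$ does not depend on $z$. Here $r(z,0)=0$, $|\partial_tr(z,t)|\le F(z)|t|$, $|S|\le F$, and $\sup_xE[F^p\mid X=x]<\infty$ for every $p$.

(R2) We have $1/C\le\iota\le C$, $E[S^2f(X)]=\int\iota f$ for bounded $f$, and $|E[Sh(X)]|\le C\|h\|_2^2$.

(R3) The Kullback–Leibler divergence $P\log(p_{\theta_0}/p_\theta)$ differs from $\int\kappa(x,h(x))\,dx$ by at most $C\|h\|_2^4$. Here $\kappa(x,0)=\partial_t\kappa(x,0)=0$ and $|\partial_t^2\kappa(x,t)-\iota(x)|\le C|t|$.

The function $\iota$ is the Fisher information at location $x$. There are three main examples. In the first two, $Z=X$ and the true density $p_0$ is bounded away from zero.

(E1) *Density estimation, square root scale.* Let $\theta=2\sqrt p$, so that $\|\theta\|_2=2$. Take $S=2/\theta_0$, $r=2\log(1+t/\theta_0)-2t/\theta_0$ and
$$\kappa=\tfrac12\theta_0t+\tfrac14t^2-\tfrac12\theta_0^2\log(1+t/\theta_0).$$
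Then $\iota=1$ and $E[Sh]=-\|h\|_2^2/4$.

(E2) *Density estimation, logarithmic scale.* Let $p_\theta\propto e^\theta$, with the free additive constant fixed by $Ph=0$. Take $S=1$, $r=0$ and $\kappa=p_0(e^t-1-t)$. Then $\iota=p_0$, and the divergence equals $\log(1+\int\kappa)$.

(E3) *Regression.* Let $Z=(X,Y)$, where $X$ has a density $\pi$ bounded above and below, and $Y$ has density $q_{\theta(X)}$ given $X$. Suppose that the first three derivatives of $t\mapsto\log q_t(Y)$ are bounded on $|t-\theta_0(X)|\le\tau$ by a function $F$ as in (R1). Suppose also that the usual information identities hold and that the information $I(\theta_0(x))$ is bounded away from zero. Take $S$ to be the score, $r$ the Taylor remainder, and $\kappa$ the conditional divergence multiplied by $\pi$. Then $\iota=\pi I(\theta_0)$. This includes Gaussian, logistic and Student errors, and binary and Poisson responses.

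### 1.2. Merging with the white noise posterior

The Gaussian counterpart of the model is the observation
$$d\mathbb X^{(n)}(x)=\theta(x)\,dx+(n\iota(x))^{-1/2}\,dW(x),\qquad x\in[0,1]^d.$$
For $\iota=1$ and $d=1$ this is the model of [3]. Write $\|f\|_\iota^2=\int\iota f^2$. The process $\mathbb W(f)=\int f\sqrt\iota\,dW$ is isonormal for this norm, and under $\theta_0$ the posterior is
$$\Pi_n^G(d\theta)\propto\exp\Big(\sqrt n\,\mathbb W(h)-\frac n2\|h\|_\iota^2\Big)\Pi(d\theta).$$
The prior $\Pi$ is a Borel probability measure on $\Theta$ and may depend on $n$.

**Definition 1.** The posteriors *merge* at $\theta_0$ if $(Z_1,\dots,Z_n)$ and $\mathbb W$ can be coupled, for each $n$, so that
$$d_n:=E\|\Pi_n-\Pi_n^G\|_{TV}\to0$$
and
$$\mathbb G_n(Sf)-\mathbb W(f)\to0\ \text{ in probability, for all }f\in L^2\text{ with }E[Sf(X)]=0.\tag{3}$$

Requirement (3) matches the efficient estimators of the two models. If $\theta$ is a function of an underlying parameter, as with hierarchical priors or inverse problems, both likelihoods depend on that parameter only through $\theta$. The distance between its two posteriors therefore also has expectation $d_n$.

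## 2. Frequentist properties of nonparametric Bayes procedures

For the last part of the next theorem, let $d=1$ and let $(e_j)_{j\ge1}$ be the real trigonometric basis, with $e_1=1$. As in [3], $H(\delta)$ for $\delta>1/2$ is the Hilbert space with squared norm $\sum_jj^{-1}(\log(j+1))^{-2\delta}f_j^2$. Let $Q$ be the identity in (E3), and the $L^2$-projection onto $\theta_0^\perp$ in (E1). When $\iota=1$, the efficient centring is
$$T_n=\theta_0+n^{-1/2}\sum_j\mathbb G_n(Se_j)e_j\in H(\delta).$$
Weak convergence of a posterior law means convergence in probability in the bounded Lipschitz metric.

**Theorem 1.** *Suppose that the posteriors merge at $\theta_0$.*

(a) *For any measurable sets $A_n$, $\Pi_n(A_n)\to0$ in probability if and only if $\Pi_n^G(A_n)\to0$ in probability. In particular, the two posteriors have the same contraction rates in every loss.*

(b) *Let $c_n(\alpha)$ and $c_n^G(\alpha)$ be the frequentist coverages of the equal-tailed $(1-\alpha)$-credible intervals for any real functional $\Psi$. For every small $\eta>0$,*
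$$c_n^G(\alpha+\eta)-o(1)\le c_n(\alpha)\le c_n^G(\alpha-\eta)+o(1).$$

(c) *The unconditional joint laws of $k$ posterior draws in the two models differ by at most $kd_n$ in total variation. The same holds for any estimator, test or credible set computed from these draws.*

(d) *Let $E[Sf(X)]=0$. The law of $\sqrt n(\Psi(\theta)-\Psi(\theta_0))-\mathbb G_n(Sf)$ under $\Pi_n$ converges weakly to $N(0,\|f\|_\iota^2)$ if and only if the same holds under $\Pi_n^G$ with $\mathbb W(f)$ in place of $\mathbb G_n(Sf)$.*

(e) *In (E1), or in (E3) with $\iota=1$, let $d=1$. The law of $\sqrt n(\theta-T_n)$ under $\Pi_n$ converges weakly in $H(\delta)$ if and only if the law of $\sqrt nh-Q\mathbb W$ under $\Pi_n^G$ does. The limits are the same.*

Part (b) covers nonregular functionals such as $\theta(x_0)$ or $\max\theta$. The theorem transfers failures of coverage as well as positive results.

## 3. Bernstein–von Mises theorems for arbitrary priors

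**Theorem 2.** *Assume Condition 1. Let $s>d$, $\gamma>s/(4s-d)$ and $B_n=B_n(s,\gamma)$. There are $b,C>0$ such that, for every $n$ and every prior, the sample and the white noise can be coupled with*
$$E\|\Pi_n-\Pi_n^G\|_{TV}\le Cn^{-b}+E\,\Pi_n(B_n^c)+E\,\Pi_n^G(B_n^c).$$
*These couplings satisfy (3) along any sequence of priors. Hence the posteriors merge whenever both concentrate on $B_n$.*

Since $s/(4s-d)<1/3$ for $s>d$, the choice $\gamma=1/3$ is always allowed.

### 3.1. Absorbing a perturbation into the noise

The following lemma is the main step. Its bound does not depend on the reference measure, and it does not require the perturbation $R$ to be small.

**Lemma 1.** *Let $\mathbb W$ be isonormal on a separable Hilbert space $\mathcal H$, with continuous paths on a compact set $\mathcal U\subset\mathcal H$. Let $R:\mathcal U\to\mathbb R$ be continuous, and let $A,\Phi:\mathcal U\to\mathcal H$ satisfy*
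$$|R(u)-R(v)-\langle A(v),u-v\rangle|\le\langle\Phi(u)-\Phi(v),u-v\rangle,\qquad u,v\in\mathcal U.\tag{4}$$
*Let $\omega>0$ be an upper bound for $E\max_u\{|\mathbb W(A(u))|+|\mathbb W(\Phi(u))|\}$ over every finite subset of $\mathcal U$. For a probability measure $\rho$ on $\mathcal U$ put*
$$\mu^t_{\mathbb W}(du)\propto e^{\mathbb W(u)+tR(u)}\rho(du).$$
*Then, on an enlarged probability space, there is a random $\Delta\in\mathcal H$ such that $\mathbb W'=\mathbb W+\langle\Delta,\cdot\rangle$ is isonormal and*
$$E\min\{1,\|\Delta\|+\|\mu^1_{\mathbb W}-\mu^0_{\mathbb W'}\|_{TV}\}\le8\omega.$$

*Proof.* Suppose first that $\mathcal U$ is finite. The vectors $u$, $A(u)$ and $\Phi(u)$ span a finite-dimensional space, on which $\mathbb W=\langle w,\cdot\rangle$ for a standard normal vector $w$. Write $\mu=\mu_w^t$ and define
$$V(t,w)=\int A\,d\mu,\qquad M(t,w)=\iint\langle\Phi(u)-\Phi(v),u-v\rangle\,\mu(du)\mu(dv).$$
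Differentiation of a $\mu$-mean in $w$ gives a covariance with $u$. Thus $M=2\operatorname{div}_w\int\Phi\,d\mu$, and Gaussian integration by parts yields
$$EM=2E\Big\langle w,\int\Phi\,d\mu\Big\rangle\le2\omega.\tag{5}$$
We also have $E|\langle w,V\rangle|\le\omega$ and $\|V\|\le\max_u\|A(u)\|\le\sqrt{\pi/2}\,\omega$.

Let $D(u,v)$ be the expression inside the absolute value in (4), so that $\iint|D|\,d\mu\,d\mu\le M$. Since $D(u,v)+D(v,u)=\langle A(u)-A(v),u-v\rangle$,
$$|\operatorname{div}_wV|=\Big|\iint D\,d\mu\,d\mu\Big|\le M.$$
The derivative of $(t,w)\mapsto\mu_w^t$ in the direction $(1,-V)$ is $(f-\int f\,d\mu)\mu$, where $f(u)=R(u)-\langle V,u\rangle$. Up to an additive constant, $f(u)=\int D(u,v)\mu(dv)$. This derivative therefore has total variation norm (half the $L^1$-norm) at most $M$.

Equip pairs $(w,\mu)$ with the metric $\min\{1,\|w-w'\|+\|\mu-\mu'\|_{TV}\}$. Let $G$ be 1-Lipschitz for it, normalised so that $|G|\le1$. The function $g(t,w)=G(w,\mu_w^t)$ is Lipschitz, and almost everywhere
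$$|\partial_tg-\langle V,\nabla_wg\rangle|\le\|V\|+M.$$
A second integration by parts gives $E\langle V,\nabla_wg\rangle=E[g\,(\langle w,V\rangle-\operatorname{div}_wV)]$. Together with (5), this shows that for almost every $t$,
$$\Big|\frac d{dt}Eg(t,w)\Big|\le E\|V\|+2EM+E|\langle w,V\rangle|\le7\omega.$$
Integrate over $t\in[0,1]$. Kantorovich–Rubinstein duality [7, Section 11.8] gives a coupling of $(w,\mu_w^1)$ and $(w',\mu_{w'}^0)$ with expected distance at most $7\omega$. Put $\Delta=w'-w$, and use the same independent noise on the orthogonal complement.

For general $\mathcal U$, replace $u$ in the exponent of $\mu^t_{\mathbb W}$ by a nearest point of a finite net. By uniform continuity and bounded convergence, a fine enough net changes both $\mu^0_{\mathbb W}$ and $\mu^1_{\mathbb W}$ by at most $\omega/2$ in expected total variation. The modified measures have densities that are constant on the cells of the net, so the finite case applies to them. ∎

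### 3.2. The merging theorem

We need two further lemmas, both proved in Section 4. For $s>d$ and $\varepsilon=n^{-\gamma}$ with $0<\gamma\le1/2$, let
$$\mathcal B=\{h:\|h\|_2\le\varepsilon,\ \|h\|_{H^s}\le1\}.$$
On this set $\|h\|_\infty\lesssim\varepsilon^{1-d/(2s)}$, which is below $\tau$ for large $n$.

**Lemma 2.** *Let $g(z,0)=0$ and $|\partial_tg(z,t)|\le F(z)|t|$ for $|t|\le\tau$, with $F$ as in (R1). For every $\eta>0$,*
$$E\sup_{h\in\mathcal B}|\mathbb G_ng(\cdot,h)|\le C_\eta n^\eta\varepsilon^{2-d/(2s)}.$$
*The same bound holds with $\mathbb W$ in place of $\mathbb G_n$ if $g$ depends only on $(x,t)$ and $F$ is constant.*

**Lemma 3.** *Let $\xi^1,\dots,\xi^n$ be independent copies of a centred random sequence $(\xi_j)_{j\ge1}$ with identity covariance. Suppose that $\sum_{j\le k}\xi_j^2\le Bk$ almost surely for all $k$, where $B\ge1$. For every $\eta>0$ there is a coupling with independent $N(0,1)$ variables $g_j$ such that*
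$$E\sum_jj^{-2-2\eta}\Big(\sum_{i=1}^n\xi^i_j-\sqrt n\,g_j\Big)^2\le C_\eta B^2\log^2(n+1).$$

*Proof of Theorem 2.* Conditioning a measure on $B_n$ changes it in total variation by the mass of $B_n^c$. We may therefore assume that $\Pi(B_n)=1$. (If $\Pi(B_n)=0$ the bound is trivial, and Step 1 supplies (3).) We may also assume that $\gamma\le1/2$ and that $n$ is large. Decrease $s$ slightly, keeping both hypotheses. By interpolation between $L^2$ and the original Sobolev space, $h\in\mathcal B$ on the support of the prior.

Call a quantity *negligible* if the expectation of its supremum in absolute value, over $\theta\in\Theta$ with $h\in\mathcal B$, is $O(n^{-b})$ for some $b>0$. The hypothesis on $\gamma$ says that $\sqrt n\,\varepsilon^{2-d/(2s)}$ is a negative power of $n$. So is $\sqrt n\,\varepsilon^2$. By Condition 1 and Lemma 2, the log-likelihood ratio equals
$$\sqrt n\,\mathbb G_n(Sh)-n\int\kappa(x,h(x))\,dx\tag{6}$$
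up to a negligible term.

*Step 1: the linear term.* Fix a small $\eta>0$, and define $\iota_n$ by $E[S^21\{F\le n^\eta\}f(X)]=\int\iota_nf$. The moment bounds give $0\le\iota-\iota_n\lesssim n^{-10}$. Put
$$S'=S\,1\{F\le n^\eta\}\sqrt{\iota/\iota_n}.$$
Then $|S'|\le2n^\eta$, $E[S'^2f(X)]=\int\iota f$ and $E(S-S')^2\lesssim n^{-10}$. In particular $\sqrt n\,\mathbb G_n((S-S')h)$ is negligible.

With independent random signs $\zeta_i$, define
$$\xi^i(f)=S'(Z_i)f(X_i)+(\zeta_i-1)P(S'f).$$
This is a centred process, linear in $f$, with variance $\|f\|_\iota^2$. By (R2),
$$\sum_i\xi^i(h)-\sqrt n\,\mathbb G_n(S'h)=P(S'h)\sum_i\zeta_i$$
is negligible.

Consider the nested spaces of piecewise polynomials of degree at most $\lfloor s\rfloor$ on dyadic cubes. Choose an orthonormal basis $(\varphi_j)$ of $L^2(\iota)$ adapted to them. A function $f$ in the span of $\varphi_1,\dots,\varphi_k$ satisfies $\|f\|_\infty^2\lesssim k\|f\|_\iota^2$. Hence Lemma 3 applies to $\xi^i_j=\xi^i(\varphi_j)$ with $B\lesssim n^{2\eta}$. Use its Gaussian variables to define $\mathbb W(\varphi_j)=g_j$.

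The projections of $h\in\mathcal B$ onto these spaces converge uniformly. By polynomial approximation on each cube, its coefficients satisfy $\sum_{j>k}h_j^2\lesssim\min(\varepsilon^2,k^{-2s/d})$. Summing over dyadic blocks gives, if $(1+\eta)d<s$,
$$\sum_jj^{2+2\eta}h_j^2\lesssim\varepsilon^{2-2(1+\eta)d/s}.$$
Thus $\sum_jg_jh_j$ converges uniformly on $\mathcal B$ almost surely, and $\mathbb W$ is continuous there. By Cauchy–Schwarz,
$$E\sup_{h\in\mathcal B}\Big|\sum_i\xi^i(h)-\sqrt n\,\mathbb W(h)\Big|\lesssim n^{2\eta}(\log n)\,\varepsilon^{1-(1+\eta)d/s}.$$
For small $\eta$ this is negligible, because $s>d$.

Lemma 3 also gives $n^{-1/2}\sum_i\xi^i(f)-\mathbb W(f)\to0$ in mean square for each $f=\varphi_j$. This extends to all $f\in L^2$, since both terms have variance $\|f\|_\iota^2$. If $E[Sf(X)]=0$, then $\xi^1(f)-Sf(X_1)\to0$ in mean square by dominated convergence. This proves (3) for $\mathbb W$.

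*Step 2: the cubic term.* Take $\mathcal H=L^2(\iota)$, $\mathcal U=\sqrt n\,\mathcal B$ and $u=\sqrt nh$. Let $\rho$ be proportional to $e^{-\|u\|_\iota^2/2}$ times the prior law of $u$. With $\tilde\kappa(x,t)=\kappa(x,t)-\iota(x)t^2/2$, put
$$R(u)=-n\int\tilde\kappa(x,h),\qquad A(u)=-\sqrt n\,\frac{\partial_t\tilde\kappa(\cdot,h)}\iota,\qquad\Phi(u)=C\sqrt n\,\frac{h|h|}\iota.$$
By (R3), for $|t|,|t'|\le\tau$,
$$|\tilde\kappa(t)-\tilde\kappa(t')-\partial_t\tilde\kappa(t')(t-t')|\le\tfrac C2(|t|+|t'|)(t-t')^2\le C(t|t|-t'|t'|)(t-t').$$
Integration over $x$ gives (4). Both $A/\sqrt n$ and $\Phi/\sqrt n$ have the form treated in Lemma 2. We can therefore take
$$\omega=C_\eta n^{1/2+\eta}\varepsilon^{2-d/(2s)},$$
which is a negative power of $n$ for small $\eta$.

Changing an unnormalised log-density by at most $a$ changes the probability measure by at most $2a$ in total variation. So (6) and Step 1 give $E\|\Pi_n-\mu^1_{\mathbb W}\|_{TV}=O(n^{-b})$, where we identify $\theta$ with $u$. Lemma 1 provides $\mathbb W'$ with $E\|\mu^1_{\mathbb W}-\mu^0_{\mathbb W'}\|_{TV}\le8\omega$. The measure $\mu^0_{\mathbb W'}$ is exactly the white noise posterior driven by $\mathbb W'$. Glue the two couplings along $\mathbb W$. Since $\|\Delta\|\to0$ in probability, (3) holds for $\mathbb W'$ too. No constant depends on the prior. ∎

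### 3.3. The exponent is sharp

**Theorem 3.** *Consider (E1) with the uniform density, so that $\theta_0=2$. Let $s\ge d$ and $\gamma<s/(4s-d)$. There are priors supported in $B_n(s,\gamma)$ for large $n$, and a smooth $\psi$ with $\int\psi=0$ and $\|\psi\|_2=1$, such that:*

(a) *under $\Pi_n^G$, the law of $\sqrt n\int h\psi-\mathbb W(\psi)$ converges weakly to $N(0,1)$;*

(b) *$\Pi_n\big(\sqrt n\int h\psi\ge\frac12\log n\big)\to1$ in probability.*

*Equal-tailed credible intervals for $\int\theta\psi$ thus have asymptotic coverage $1-\alpha$ in white noise and $0$ in density estimation.*

For $s<d$, the example constructed for smoothness $d$ can be placed in $B_n(s,s/(2s+d))$, since $s/(2s+d)<1/3$. So below smoothness $d$, even contraction at the minimax rate does not ensure merging. For $d=1$, the densities in the example lie in a fixed Lipschitz ball and are bounded below. On such a set the two experiments are asymptotically equivalent [17].

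Theorem 3 limits statements that hold for all priors. Particular priors may merge under weaker conditions, and we do not address that question.

### 3.4. Conditions on the prior

Let $(e_j)$ be the trigonometric basis, or a sufficiently regular boundary-corrected wavelet basis, ordered by frequency. Let $P_K$ be the projection onto its first $K$ elements. The norm $\|f\|_s^2=\sum_jj^{2s/d}f_j^2$ dominates the $H^s$-norm up to a constant.

**Condition 2.** For some $s>d$, $0<a<1/3$ and $C>0$, with $K=\lceil n^a\rceil$, we have $\|\theta_0\|_s<\infty$ and, for large $n$,
$$\Pi(\|h\|_2^2\le CK/n)\ge e^{-CK}.$$
Moreover, the set $\Theta_n=\{\|\theta\|_2\le n^2,\ \|\theta-P_K\theta\|_s\le1\}$ satisfies $K^{-1}\log\Pi(\Theta_n^c)\to-\infty$.

In (E3) we assume from now on that the Hellinger distance $d_H$ satisfies
$$d_H(q_t,q_{t'})\le C|t-t'|,\qquad d_H(q_t,q_{\theta_0(x)})\ge c\min(1,|t-\theta_0(x)|)$$
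for all $t,t',x$. This holds for the location families listed there, and for logistic and probit regression.

**Theorem 4.** *In each of (E1)–(E3), Condition 2 implies that the posteriors merge at $\theta_0$.*

### 3.5. Product priors and adaptive priors

Let $d=1$, use the trigonometric basis, and consider the series
$$\sum_{j\ge1}j^{-\alpha-1/2}\zeta_je_j\tag{7}$$
with i.i.d. coefficients $\zeta_j$, in two settings.

(P) The exponent $\alpha>1$ is fixed, $|\theta_{0,j}|\le Mj^{-\alpha-1/2}$, and $\delta>1/2$. The $\zeta_j$ have sub-Gaussian tails and a bounded density that is continuous and positive on an open interval containing $[-M,M]$.

(A) The $\zeta_j$ are standard normal, $\alpha-\alpha_0$ has an independent exponential prior for some $\alpha_0>1$, and $\delta>2$. The truth is self-similar with some unknown smoothness $\beta>\alpha_0$. That is, $|\theta_{0,j}|\le Mj^{-\beta-1/2}$, and $\sum_{j=N}^{2N}\theta_{0,j}^2\ge cN^{-2\beta}$ for all large $N$.

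In regression the prior is the law of (7). In (E1), let $g$ be the series (7) without its first term. The prior is the law of $\theta=g+(4-\|g\|_2^2)^{1/2}$, conditioned on this function being well defined and positive.

**Corollary 1.** *Consider (E1), or (E3) with $\iota=1$. Under (P) or (A), the posterior law of $\sqrt n(\theta-T_n)$ converges weakly in $H(\delta)$ to the law of $Q\mathbb W$.*

The limit is the efficient Gaussian law of the model. Case (P) carries the theorem of [3] over to nonconjugate priors combined with non-Gaussian likelihoods. Case (A) is a nonparametric BvM theorem for a hierarchical prior that adapts to the unknown smoothness.

## 4. Remaining proofs

*Proof of Theorem 1.* Parts (a) and (d) follow directly from Definition 1.

For (b), the interval contains $\Psi(\theta_0)$ exactly when both $\{\Psi\le\Psi(\theta_0)\}$ and $\{\Psi\ge\Psi(\theta_0)\}$ have posterior probability at least $\alpha/2$. Under the coupling, these probabilities differ between the models by $o_P(1)$.

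For (c), use $\|\mu^{\otimes k}-\nu^{\otimes k}\|_{TV}\le k\|\mu-\nu\|_{TV}$ and average over the data.

For (e), note that $\mathbb G_n(Se_j)=\mathbb G_n(SQe_j)$, because $S\theta_0$ is constant in (E1). Also $E[SQe_j(X)]=0$. By (3), each coordinate of $\sqrt n(T_n-\theta_0)-Q\mathbb W$ tends to zero in probability. The coordinates have second moments at most 4, and the weights defining $H(\delta)$ are summable. The difference therefore tends to zero in $H(\delta)$. ∎

*Proof of Lemma 2.* Divide the cube into $K=\lceil\varepsilon^{-1/s}\rceil^d$ equal cubes $J$. Note that $K\le n$ for large $n$. Let $h_J$ be the restriction of $h$ to $J$, rescaled to the unit cube. The $H^s$-norm is equivalent to the $L^2$-norm plus the top-order seminorm, and the square of this seminorm is superadditive over disjoint cubes. Hence
$$\sum_J\|h_J\|_{H^s}^2\lesssim K\big(\|h\|_2^2+K^{-2s/d}\|h\|_{H^s}^2\big)\lesssim K\varepsilon^2.\tag{8}$$
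Let $a_J$ be the smallest number of the form $2^m\varepsilon$, $m\ge0$, that is at least $\|h_J\|_{H^s}$. Then $\sum_Ja_J^2\lesssim K\varepsilon^2$, and only $O(\log n)$ values of $a_J$ can occur.

For such a value $a$, define
$$Y_{J,a}=a^{-2}\sup|\mathbb G_n(1_Jg(\cdot,f))|,$$
where the supremum is over $f$ with $\|f_J\|_{H^s}\le a$ and $|f|\le\tau$ on $J$. On this class, which contains $0$,
$$|g(z,f)-g(z,f')|\lesssim aF(z)\|f_J-f'_J\|_\infty.$$
The unit ball of $H^s$ has entropy $O(t^{-d/s})$ at scale $t$ in the supremum norm, and $d/s<2$. Apply symmetrisation, Dudley's bound conditionally on the data, and Rosenthal's inequality (see [11]). For every $p\ge2$ they give
$$\|Y_{J,a}\|_{L^p}\lesssim\big\|(P_nF^21_J)^{1/2}\big\|_{L^p}\lesssim K^{-1/2}.$$
For $\mathbb W$, Dudley's bound gives the same estimate directly. Therefore $E\max_{J,a}Y_{J,a}\lesssim(K\log n)^{1/p}K^{-1/2}$.

The supremum in the lemma is at most $CK\varepsilon^2\max_{J,a}Y_{J,a}$. Since $\sqrt K\varepsilon^2\asymp\varepsilon^{2-d/(2s)}$, it remains to take $p$ large. ∎

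*Proof of Lemma 3.* We begin with a finite-dimensional estimate. Let $Y$ be a centred random vector with $|Y|\le\beta\le1$ and covariance $\Sigma=\operatorname{diag}(\sigma_j)$. Put $\varrho=\sum_j\sigma_j^2$, and let $G\sim N(0,I)$ be independent of $Y$. We claim that
$$\mathrm{KL}\big(G+Y\,\|\,N(0,I+\Sigma)\big)\le C\beta^2\varrho.\tag{9}$$

Let $Y'$ be an independent copy of $Y$. A Gaussian integral shows that the $\chi^2$-divergence, which dominates the left side, equals $Ee^T-1$. Here $T=U-V+c_0$, with
$$U=\sum_j\frac{1+\sigma_j}{1+2\sigma_j}Y_jY_j',\qquad V=\sum_j\frac{\sigma_j(Y_j^2+Y_j'^2)}{2(1+2\sigma_j)},\qquad c_0=\sum_j\log\frac{1+\sigma_j}{\sqrt{1+2\sigma_j}}.$$
We have $\sigma_j\le\beta^2$, $\varrho\le\beta^4$, $0\le V\le\beta^4$ and $|T|\le C\beta^2$. Up to errors $O(\beta^2\varrho)$,
$$EU^2=\varrho,\qquad EV=\varrho,\qquad c_0=\varrho/2,\qquad E(V-c_0)^2=0.$$
Also $EU=0$ and $E[U(V-c_0)]=0$, since $U$ has mean zero given either $Y$ or $Y'$. Thus $ET=-\varrho/2+O(\beta^2\varrho)$ and $ET^2=\varrho+O(\beta^2\varrho)$. The inequality $e^T\le1+T+T^2/2+C\beta^2T^2$ proves (9).

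Now put $t_j=C_0Bj^{1+\eta}$, where $C_0=\sum_jj^{-1-\eta}$. Summation by parts gives $\sum_j\xi_j^2/t_j\le1$. Let $\Gamma_m$ have independent $N(0,m+t_j)$ coordinates and be independent of $\xi$. Let $\mathcal W$ be the quadratic Wasserstein distance for the squared norm $\sum_jj^{-2-2\eta}x_j^2$. We show that, with $\ell=m+1$,
$$\mathcal W(\Gamma_m+\xi,\Gamma_\ell)\le CB/\ell,\qquad m\ge0.\tag{10}$$

Let $D_k$ be the Kullback–Leibler divergence between the first $k$ coordinates of these two sequences, with $D_0=0$. Apply (9) to $Y_j=\xi_j/\sqrt{m+t_j}$, $j\le k$. Since $m+t_j\ge\max(\ell,j)$, we can take $\beta^2=\min(1,Bk/\ell)$, and $\varrho\le2\min(k,\ell)/\ell^2$. Hence
$$D_k\le CB\min(k,\ell)^2/\ell^3.$$

Couple the coordinates successively by their conditional quantiles. Talagrand's inequality [24] states that $W_2^2(\nu,N(0,v))\le2v\,\mathrm{KL}(\nu\|N(0,v))$. By the chain rule, coordinate $j$ has mean squared error at most $2(\ell+t_j)(D_j-D_{j-1})$. The sequence $b_j=j^{-2-2\eta}(\ell+t_j)$ decreases to zero, so
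$$\mathcal W^2(\Gamma_m+\xi,\Gamma_\ell)\le2\sum_j(b_j-b_{j+1})D_j\lesssim\frac B{\ell^3}\sum_{j\le\ell}jb_j\lesssim\frac{B^2}{\ell^2}.$$
This is (10).

Adding a common independent summand does not increase $\mathcal W$. Summing (10) over $0\le m<n$ therefore gives
$$\mathcal W\Big(\Gamma_0+\sum_i\xi^i,\ \Gamma_0+\sqrt n\,g\Big)\lesssim B\log(n+1).$$
Removing $\Gamma_0$ from both sides costs at most $2(\sum_jj^{-2-2\eta}t_j)^{1/2}\lesssim\sqrt B$. Finally, draw the summands from their conditional law given the sum. ∎

*Proof of Theorem 3.* The prior has two components. Their marginal likelihoods nearly agree in white noise, but react differently to a small change of the Fisher information.

*Parameters.* Put $\gamma_*=s/(4s-d)$ and
$$\varepsilon=n^{-\gamma_*},\qquad K=\lceil\varepsilon^{-1/s}\rceil^d,\qquad k=\max\{2,(\varepsilon K)^{-1}\},\qquad c=\varepsilon n^\eta.$$
Choose $\eta>0$ so small that $\gamma_*-\eta>\max(\gamma,1/4)$ and $n^\eta=o(K)$. Since $n\varepsilon^4K\asymp1$ and $\varepsilon K\lesssim1$,
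$$k\sqrt{K/n}\asymp\varepsilon,\qquad k^2K^{3/2}\asymp\sqrt n,\qquad kcK\asymp n^\eta,\qquad\sqrt n\,c^2\to0.\tag{11}$$

Take disjoint closed cubes $J_1,J_2\subset(0,1)^d$ and a smooth $\phi$ with integral zero, equal to 1 on $J_1$ and to 0 on $J_2$. Let $\psi$ be supported in $J_2$. Let $f_1,\dots,f_K$ be orthonormal rescaled copies of a smooth bump with integral zero, with disjoint supports of volume $\asymp1/K$ in $J_1$. For $u\in[-2k,2k]^K$ and $|t|\le\log n$, define
$$v=c\phi+n^{-1/2}\Big(\sum_ju_jf_j+t\psi\Big),\qquad\theta=\frac{2+v}{(1+\|v\|_2^2/4)^{1/2}}.$$
Then $\|\theta\|_2=2$, $\|h\|_\infty\lesssim c$ and $\|h\|_{H^s}\lesssim\varepsilon K^{s/d}\lesssim1$. So $\theta\in B_n(s,\gamma)$ for large $n$.

*Likelihoods.* The expansions below are uniform in $(u,t)$ and omit terms that do not depend on $(u,t)$. The normalising factor of $\theta$ is $1+O(c^2)$, and $\sqrt n\sup|\mathbb W(v)|=O_P(\sqrt nc+1/\varepsilon)$. Hence the white noise log-likelihood is
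$$w\cdot u-\tfrac12|u|^2+w_0t-\tfrac12t^2+o_P(1),\qquad w_j=\mathbb W(f_j),\quad w_0=\mathbb W(\psi).\tag{12}$$

The log-likelihood of the sample is
$$2\sum_i\log(1+v(X_i)/2)-n\|v\|_2^2/4+O(nc^4).$$
On $J_1$, expand the logarithm around $v=c$. The cubic remainder is $O_P(k^3K^{3/2}/\sqrt n)$. Replacing each $P_nf_j^2$ by 1 costs $O_P(k^2K^{3/2}/\sqrt n)$. The terms involving $t$ are $O_P(\log^2n)$. With $b=(1+c/2)^{-1}$ and $\hat w_j=\mathbb G_nf_j$, (11) shows that the log-likelihood is
$$b\,\hat w\cdot u-\tfrac12|u|^2+\lambda|u|^2+O_P(k+\log^2n),\qquad\lambda=\frac{1-b^2}4\asymp c.\tag{13}$$

*The prior.* A positive stable variable $L$ of index $a\in(0,1)$ satisfies $Ee^{-xL}=e^{-x^a}$. For independent copies $L_i$ and $x_i\ge0$, the sum $\sum_iL_ix_i$ has the law of $L(\sum_ix_i^a)^{1/a}$. Also $a\log L$ is tight uniformly in $a$, because $(E_0/L)^a$ is standard exponential for an independent standard exponential $E_0$.

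For $\sigma,\sigma'\in\{-1,1\}^K$, take independent stable variables $L_\sigma$ of index $1/(2k)$ and $L_{\sigma\sigma'}$ of index $1/k$, independent of the data. Put
$$\nu_1=4^{-kK}\sum_\sigma L_\sigma\delta_{2k\sigma},\qquad\nu_2=4^{-kK}\sum_{\sigma,\sigma'}L_{\sigma\sigma'}\delta_{k(\sigma+\sigma')}.$$
The prior on $(u,t)$ is proportional to
$$e^{|u|^2/2}\Big(n^{-k}\,\nu_1\otimes\delta_{\log n}+\nu_2\otimes\mathrm{Unif}[-\log n,\log n]\Big).$$

Let $M_i(y,\ell)=\int e^{y\cdot u+\ell|u|^2}\nu_i(du)$. By stability, for fixed $(y,\ell)$,
$$M_1\overset d=L\prod_j\big(e^{4k\ell}\cosh^2y_j\big)^k,\qquad M_2\overset d=L'\prod_j\Big(\frac{1+e^{4k\ell}\cosh2y_j}2\Big)^k,$$
where $L$ and $L'$ have indices $1/(2k)$ and $1/k$. Consequently
$$\frac1k\log\frac{M_1}{M_2}=\sum_j\log\frac{1+\cosh2y_j}{e^{-4k\ell}+\cosh2y_j}+O_P(1),\tag{14}$$
with a remainder that is tight uniformly in $(y,\ell)$.

*The posteriors.* In white noise we use (14) with $(y,\ell)=(w,0)$, and the sum vanishes. By (12), the posterior log-odds of the first component are
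$$-k\log n-\tfrac12\log^2n+O_P(k+\log n)\to-\infty.$$
On the second component, the posterior of $t$ approaches $N(w_0,1)$. Since $\sqrt n\int h\psi=t(1+O(c^2))$, statement (a) follows.

For the sample we use $(y,\ell)=(b\hat w,\lambda)$. As $E|\hat w|^2=K$, with probability tending to one at least $K/2$ indices satisfy $\hat w_j^2\le2\log n$. Every term of the sum in (14) is at least $(1-e^{-4k\lambda})/(1+\cosh2y_j)\ge0$, and $k\lambda\to0$. By (11), the sum is therefore at least $k\lambda Kn^{-o(1)}=n^{\eta-o(1)}$. By (13), the log-odds of the first component are at least
$$kn^{\eta-o(1)}-k\log n-O_P(k+\log^2n)\to\infty.$$
On that component $t=\log n$, which gives (b).

These limits hold in probability jointly over the data and the stable weights. By Fubini's theorem we can fix, for each $n$, a realisation of the weights for which both (a) and (b) hold. ∎

*Proof of Theorem 4.* For $f$ in the range of $P_K$ we use the standard inequalities
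$$\|f\|_\infty\lesssim\sqrt K\|f\|_2,\qquad\|\nabla f\|_\infty\lesssim K^{1/d}\|f\|_\infty.$$
On $\Theta_n$ we also have $\|h-P_Kh\|_\infty\lesssim K^{1/2-s/d}\to0$.

If $\theta\in\Theta_n$ and $\|h\|_2^2\le CK/n$, it follows that $\|h\|_\infty=o(1)$. By Condition 1, the mean and variance of the log-likelihood ratio of one observation are then $O(K/n)$. These parameters have prior mass at least $e^{-CK}/2$.

Put $\epsilon_n=n^{-1/3}/\log n$. The entropy of $\Theta_n$ at scale $\epsilon_n$ in the supremum norm is $O(K\log n+\epsilon_n^{-d/s})=o(n\epsilon_n^2)$. In all three examples, small Hellinger distances are bounded by a multiple of this norm. These are the prior mass, entropy and remaining mass conditions of the general contraction theorems [10, Sections 8.2 and 8.3]. Hence $\Pi_n^G$ concentrates on $\Theta_n\cap\{\|h\|_2\lesssim\epsilon_n\}$, and $\Pi_n$ concentrates on $\Theta_n\cap\{d_H(p_\theta,p_{\theta_0})\lesssim\epsilon_n\}$.

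On the latter set $\int\min(1,\bar h^2)\lesssim\epsilon_n^2$, where $\bar h=h$ in (E1) and (E3), and $\bar h=h-\log Pe^h$ in (E2). Suppose that $\|P_K\bar h\|_\infty\ge1/2$. The gradient bound then gives $|\bar h|\ge1/8$ on a set of volume at least $c/K$, which contradicts $K\epsilon_n^2\to0$. So $\|\bar h\|_\infty\le1$ and $\|\bar h\|_2\lesssim\epsilon_n$. In (E2) this bound passes to $h=\bar h-P\bar h$.

Choose $s'\in(d,s]$ with $as'/d\le1/3$. On both sets,
$$\|h\|_{s'}\lesssim K^{s'/d}\epsilon_n+1\lesssim1.$$
Both posteriors therefore concentrate on $B_n(s',1/3)$, and Theorem 2 applies. ∎

*Proof of Corollary 1.* We first check Condition 2 for (7), writing $\alpha_0=\alpha$ in case (P). Take $1<s<\alpha_0$ and $1/(2\alpha_0+1)<a<1/3$. Chernoff's inequality gives
$$\Pi(\|\theta-P_K\theta\|_s>1)\le\exp(-cK^{1+2(\alpha_0-s)}),\qquad\Pi(\|\theta\|_2>n^2)\lesssim e^{-cn^4}.$$
For the prior mass, restrict to $\alpha\le\beta$ in case (A), and let $m=\lceil n^{1/(2\alpha_0+1)}\rceil$. With probability at least $(c/\sqrt n)^m$, the first $m$ coefficients are within $n^{-1/2}$ of those of $\theta_0$. Independently, given $\alpha$, the others contribute $O(m/n)$ to $\|h\|_2^2$ with probability at least $1/2$. Since $m\log n=o(K)$, the condition holds.

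The prior in (E1) inherits Condition 2. Indeed, write $\theta_0=a_0+g_0$ with $a_0=\int\theta_0>0$. The map $g\mapsto\theta$ is $L^2$-Lipschitz near $g_0$, and the conditioning event contains the part of the small ball that lies in $\Theta_n$. By Theorems 4 and 1(e), it remains to identify the limit in white noise.

For the prior (7), the white noise posterior law of $\sqrt nh-\mathbb W$ converges weakly in $H(\delta)$ to the law of $\mathbb W$. Under (P) this is [3, Theorem 9]. Under (A), it is [18, Theorem 3.2] when the exponential prior for $\alpha$ lives on all of $(0,\infty)$. We check that the corresponding posterior gives vanishing mass to $\alpha\le\alpha_0$. By [15], it contracts in $L^2$ at rate $n^{-\beta'/(2\beta'+1)}$ for every $\beta'<\beta$. Given $\alpha\le\alpha_0$, it is Gaussian, and its first $m-1$ coordinates have variance at least $1/(2n)$. By Anderson's inequality it then gives uniformly vanishing mass to balls of that radius when $\beta'>\alpha_0$. So restricting to $\alpha>\alpha_0$ does not change the limit. This settles (E3).

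In (E1), put $U=\sqrt nh$. The white noise posterior of $g$ is the posterior under (7), multiplied by the indicator of the conditioning event and by the bounded weight $\exp(-(U_1-\mathbb W(e_1))^2/2)$. Before this reweighting, the proof of Theorem 4 shows that with posterior probability tending to one, $\|g-g_0\|_2\le n^{-1/3}$ and $\|g-g_0\|_\infty=o(1)$. On this event the indicator equals one, and
$$U_1=-\langle g_0,U\rangle/a_0+o(1).$$
The functional $\langle g_0,\cdot\rangle$ is continuous on $H(\delta)$, as $\|g_0\|_s<\infty$. The weight is thus asymptotically a bounded Lipschitz function of the rescaled draw, and its posterior mean is bounded away from zero in probability. We may therefore reweight the Gaussian limit.

Only the plane spanned by $e_1$ and $g_0$ is affected. In that plane the resulting law lives on $\{\langle\theta_0,U\rangle=0\}$ and has density proportional to $\exp(-|U-\mathbb W|^2/2)$. Hence $U-Q\mathbb W$ is asymptotically centred Gaussian with covariance $Q$, as required. ∎
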